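\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{cor}{Corollary} \newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem} \newtheorem{prop}{Proposition}
\newenvironment{proof}{\noindent {\sc Proof:}}{$\Box$ \vspace{2 ex}}
\newcommand{\E}{\mathbb{E}} \newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ent}{\mathbf{H}} \newcommand{\Inf}{\mathbf{I}}
\newcommand{\df}{\operatorname{def}} \newcommand{\rk}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}} \newcommand{\off}{\operatorname{off}}
\newcommand{\eps}{\varepsilon} \newcommand{\cG}{\mathcal{G}}
\begin{document}

\begin{center}
Universality of the Whole Rational Canonical Form of a Random Matrix
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The conjugacy class of an $n \times n$ matrix with independent balanced
entries over a finite field is shown to be within total variation distance
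$O(e^{-cn})$ of the class of a uniform matrix. The Hall-Littlewood
description of a random element of $GL(n,q)$ therefore holds for such
matrices, for irreducible polynomials of all degrees at once. The hypothesis
and the exponential form of the error are best possible. Working modulo
several primes gives an unconditional proof of the conjecture of Babai and
Vu-Wood that a random integer matrix has irreducible characteristic
polynomial, and shows that the Galois group is $S_n$.
\end{abstract}

\section{Introduction}

A square matrix over $F_q$ is determined up to conjugacy by its rational
canonical form, which attaches a partition $\lambda_{\phi}$ to every monic
irreducible polynomial $\phi$. Fulman \cite[Theorem 3]{Ful} found the joint
law of these partitions for a uniform element of $GL(n,q)$. If the dimension
$n$ is itself random, with probability $(1-u)u^n$, then the $\lambda_{\phi}$
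are independent and follow measures built from the Hall-Littlewood
polynomials. His proof uses the exact sizes of conjugacy classes. It does not
apply when the entries come from a biased coin over $F_2$, say, or from
$\{0,1\}$ in $F_5$.

For such matrices much has been learned about a fixed finite set of
polynomials $\phi$. Luh, Meehan and Nguyen \cite{LMN} found the chance that a
given $\phi$ divides the characteristic polynomial. Shen \cite{Sh1}, using
work of Cheong and Yu \cite{CY} and the moment method of Wood \cite{Wood},
showed that finitely many $\lambda_{\phi}$ have the same joint limit as in the
uniform case. He later found how sparse the matrix may be for this to hold
\cite{Sh3}, and estimated the moments for target modules of dimension
$O(\log n)$ \cite{Sh2}. These results see only a small part of the canonical
form, since almost all of the dimension belongs to polynomials of degree
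comparable to $n$.

Theorem \ref{main} of Section \ref{Universality} treats the entire canonical
form. Call a random variable $\eps$-balanced if it gives mass at most $1-\eps$
to each coset of each proper additive subgroup. Over a prime field this just
says that no value has probability above $1-\eps$. If $A$ has independent
$\eps$-balanced entries and $A^{\rm unif}$ is uniform, then
\[ d_{TV}\big(\mbox{class of } A,\ \mbox{class of } A^{\rm unif}\big)
= O(e^{-cn}), \]
with constants depending only on $q$ and $\eps$. The theorem also holds over a
product of finite fields. This leads to Theorem \ref{Galois}: the
characteristic polynomial of a matrix with independent, bounded, non-degenerate
integer entries is irreducible with Galois group $S_n$, with probability
tending to one. Eberhard \cite{Eb} proved irreducibility, with Galois group
containing $A_n$, under the extended Riemann hypothesis or for entries uniform
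modulo a product of four primes. He left open the choice between $A_n$ and
$S_n$.

The main difficulty is that a row of $A$ may carry far less entropy than the
$n \log q$ needed to specify a characteristic polynomial. We therefore study
$A$ together with extra rows and columns. The polynomial Freiman-Ruzsa theorem
\cite{GGMT} shows that these have nearly full entropy in a basis which puts
$A$ in canonical form. Fourier analysis then shows that making one column of
$A$ uniform is enough to equidistribute everything. The cost of that
replacement is controlled by the same problem with a few more columns, and
this gives a contracting recursion.

Several ideas are borrowed. Separating sparse vectors from the rest follows
Wood \cite{Wood}. Conditioning on samples to reduce mutual information is due
to Montanari \cite{Mon} and to Raghavendra and Tan \cite{RT}. Abbe, Sandon,
Shashkov and Viazovska \cite{ASSV} used the Freiman-Ruzsa theorem to force
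entropy growth in their work on Reed-Muller codes.

Sections \ref{Notation} and \ref{Background} fix notation and record the tools
used. Section \ref{Conjugating} studies the matrices which conjugate $A$ to
canonical form, and Section \ref{Entropy} contains the entropy argument.
Sections \ref{Low} and \ref{Averaging} carry out the Fourier analysis. Section
\ref{Universality} proves the main theorem. Sections \ref{HL} and
\ref{Integer} give the applications, and Section \ref{Suggestions} lists some
open problems.

\section{Notation} \label{Notation}

Fix a ring $R = F_{q_1} \times \cdots \times F_{q_r}$ and $0<\eps \leq 1/2$. A
matrix over $R$ has $r$ components, one over each field. Unless otherwise
stated, constants depend only on $R$ and $\eps$. The letter $c$ denotes a
positive constant which may change from line to line, and $n$ is large.

Let $\chi$ be an additive character of $R$ which is non-trivial on each factor.
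Every additive character has the form $x \mapsto \chi(tx)$. There is a constant
$0<\rho<1$ such that every $\eps$-balanced $x \in R$ satisfies
\begin{equation} \label{rho}
|\E \chi(tx)| \leq \rho^{\#\{i \,:\, t_i \neq 0\}} .
\end{equation}
Indeed, for $t \neq 0$ two independent copies of $x$ give different values of
$\chi(tx)$ with probability at least $\eps$. Put
$\theta = \max_i (1+(q_i-1)\rho)/q_i<1$.

Let $G=R^n$, and let $\pi_L:G \to G/L$ be the quotient map by an additive
subgroup $L$. The weight $|z|$ of a vector is its number of non-zero
coordinates, and $z$ is $\delta$-sparse if $|z| \leq \delta n$. There are at
most $e^{\beta(\delta)n}$ such vectors, where $\beta(\delta) \to 0$ as
$\delta \to 0$.

The uniform measure on any finite set is written $U$, and $\|\cdot\|$ is the
norm of $L^2(U)$. Entropy, mutual information and relative entropy are written
$\Ent$, $\Inf$ and $D(\cdot\|\cdot)$. If $X$ takes values in a finite set $S$,
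its deficiency given $Y$ is
\[ \df(X|Y) = \log |S| - \Ent(X|Y). \]

The following notation is special to this paper.

\begin{enumerate}

\item $\Omega(n,k)$ is the set of triples $(A,B,C)$ of matrices over $R$ of
sizes $n \times n$, $k \times n$ and $n \times k$. The group $GL(n,R)$ acts by
\[ g \cdot (A,B,C) = (gAg^{-1},Bg^{-1},gC). \]
A set or function is invariant if this action preserves it.

\item A law $P$ on matrices, vectors or triples is admissible if all entries are
independent and $\eps$-balanced. They need not be identically distributed. Note
that $U$ is admissible. For triples, $\bar{P}$ is the average of $P$ over
$GL(n,R)$.

\item Taking suprema over admissible laws on $\Omega(n,k)$, define
\begin{eqnarray*}
\Delta(n,k) & = & \sup D(\bar{P}\|U), \\
\Phi(n,k,t) & = & \sup \{ P(S) : S \mbox{ invariant},\ U(S) \leq e^{-t} \}.
\end{eqnarray*}

\end{enumerate}

If $B$ has fewer than $k$ rows or $C$ has fewer than $k$ columns, we append
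independent uniform ones. Thus $\Delta(n,k)$ and $\Phi(n,k,t)$ bound the
corresponding quantities for such triples too.

\section{Tools from Probability and Additive Combinatorics} \label{Background}

Five facts are used below, and we refer to them by name. In the first two, $x$
is an admissible vector in $F_q^n$, where $F_q$ is a factor of $R$.

\begin{enumerate}

\item Odlyzko Bound. If $z_1,\ldots,z_t$ are linearly independent vectors over
an extension of $F_q$, then the $z_i \cdot x$ take prescribed values with
probability at most $(1-\eps)^t$. This is because the equations determine some
$t$ coordinates of $x$ from the others.

\item Fourier Bound. For a subspace $Z$ of $F_q^n$ let
$\sigma(Z) = \sum_{z \in Z} \rho^{|z|}$. The values $z \cdot x$, $z \in Z$, are
as prescribed with probability at most $\sigma(Z)/|Z|$, by Fourier inversion.
Moreover $\sigma(Z) \leq (\theta q)^{\dim Z}$, as one sees by keeping only
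$\dim Z$ coordinates which parametrize $Z$.

\item Gibbs Inequality. For probability measures $P,Q$ and a function $f$,
\[ \E_P f \leq D(P\|Q) + \log \E_Q e^f . \]
In particular $P(S) \log (1/Q(S)) \leq D(P\|Q) + \log 2$ for every set $S$.

\item Freiman-Ruzsa Theorem \cite[Theorem 1.3]{GGMT}. For $G$-valued $X,Y$ let
\[ d[X;Y] = \Ent(X'-Y') - \tfrac12 \Ent(X) - \tfrac12 \Ent(Y), \]
where $X',Y'$ are independent copies. Every $X$ admits a subgroup $L$ with
$d[X;U_L] = O(d[X;X])$. Here $U_L$ is uniform on $L$, and the implied constant
depends only on the exponent of $G$.

We have $d[X;U_L] = \Ent(\pi_L X) + \frac12(\log|L| - \Ent(X))$ and
$\Ent(X) \leq \Ent(\pi_L X) + \log |L|$. Hence, for a constant $\Gamma_0$,
\[ \Ent(\pi_L X) \leq \Gamma_0\, d[X;X], \qquad
\df(X) \leq \log [G:L] + \Gamma_0\, d[X;X]. \]

\item Balog-Szemer\'edi-Gowers Inequality \cite[Lemma 3.3]{Tao}. Let $X,Y$ be
$G$-valued and possibly dependent, and let $X_y$ be $X$ conditioned on $Y=y$.
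Averaging over the law of $Y$,
\[ \E_y\, d[X_y;X_y] \leq 3\Inf(X;Y) + 2\Ent(X+Y) - \Ent(X) - \Ent(Y). \]

Since this form differs slightly from Tao's, we repeat his argument. Let
$X_1,X_2$ be independent copies of $X$ given $Y$, and let $Y'$ be an independent
copy of $Y$ given $(X_1,X_2)$. Each of $(X_1,X_2,Y)$ and $(X_1+Y',X_2+Y',Y)$
determines $(X_1-X_2,Y)$, and together they determine $Y'$. Submodularity gives
\[ \Ent(X_1-X_2,Y) \leq 2\Ent(X+Y) + \Ent(Y) - \Ent(Y|X_1,X_2). \]
Now use $\Ent(Y|X_1,X_2) \geq \Ent(Y) - 2\Inf(X;Y)$, and subtract $\Ent(X,Y)$
from both sides.

\end{enumerate}

We also use the fact that a uniform square matrix over a finite field is
invertible with probability greater than $1/4$.

\section{Conjugating a Matrix to Canonical Form} \label{Conjugating}

In this section $A$ is an admissible $n \times n$ matrix. Lemma \ref{spread}
says that a matrix conjugating $A$ to a fixed matrix is hard to predict modulo
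any subgroup.

\begin{lemma} \label{spread} There is $c_1>0$ with the following property. Fix a
matrix $A_0$, a subgroup $L$ of $G$ and a homomorphism $f:G \to G/L$. The
probability that some $V \in GL(n,R)$ satisfies $VA=A_0V$ and $\pi_L V=f$ is at
most $e^{O(n)} [G:L]^{-c_1 n}$.
\end{lemma}

\begin{proof}
The map $\pi_L V$ determines the row vector $\xi V$ for each of the $[G:L]$ row
vectors $\xi$ with $\chi(\xi L)=\{1\}$. In some component $F_q$ these $\xi$ span
a space $W$ of dimension $w \geq \log[G:L]/\log|R|$. We work in that component,
where $\xi V$ is now prescribed for all $\xi \in W$. Choose constants
$\delta,\eta>0$ with $\theta e^{\beta(\delta)} q^{\eta}<1$ and
$q^{\eta}\rho^{\delta}<1$. It suffices to bound the probability by
$4\theta^{un}$, where $u=\lfloor \eta w \rfloor$.

We first construct the chains of Brunovsk\'y's normal form \cite{Bru}. Put
$W_0=0$ and $W_{b+1}=W+W_bA_0$. Multiplication by $A_0$ maps $W_b/W_{b-1}$ onto
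$W_{b+1}/W_b$. So there are a basis $\xi_1,\ldots,\xi_w$ of $W$ and lengths
$l_a \geq 1$ such that $\xi_aA_0^{l_a} \in W_{l_a}$, and the $\xi_aA_0^{b-1}$
with $l_a \geq b$ form a basis of $W_b/W_{b-1}$. Write
$\xi_aA_0^{l_a} = \sum_{b<l_a} \zeta_{a,b}A_0^b$ with $\zeta_{a,b} \in W$, and
set
\[ \xi_{a,1}=\xi_a, \qquad \xi_{a,b+1}=\xi_{a,b}A_0-\zeta_{a,l_a-b}
\qquad (1 \leq b<l_a). \]
The $\xi_{a,b}$ are linearly independent, and $\xi_{a,l_a}A_0 \in W$.

Keep the $u$ shortest chains. Their total length $s$ is at most
$un/w \leq \eta n$. If $V$ exists, the $s$ vectors $z_{a,b}=\xi_{a,b}V$ are
independent. The $u$ vectors $z_{a,1}$ are prescribed, and so are the vectors
$z_{a,b}A-z_{a,b+1}$ and $z_{a,l_a}A$. For a fixed choice of the other $s-u$
vectors, the Fourier Bound shows that these equations hold with probability at
most $q^{-sn}\sigma(Z)^n$, where $Z$ is the span of all the $z_{a,b}$.

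Let $Z_1$ be spanned by the $z_{a,1}$ and the $\delta$-sparse vectors of $Z$, and
write $\dim Z_1=u+i$. Then $\sigma(Z) \leq \sigma(Z_1)+q^s\rho^{\delta n}$, so
$\sigma(Z)^n \leq 2(\theta q)^{(u+i)n}$. The number of choices with a given $i$
is at most $e^{\beta(\delta)ni}q^{si}q^{(s-u-i)n}$. To see this, choose $i$
sparse vectors independent modulo the $z_{a,1}$, and choose their coordinates in
the basis $z_{a,b}$. These relations determine $i$ of the unknown vectors from
the rest. Summing gives the bound
\[ 2\theta^{un}\sum_{i \geq 0}\big(\theta^n e^{\beta(\delta)n}q^s\big)^i
\leq 4\theta^{un}. \]
\end{proof}

The next lemma shows that $A$ rarely falls in a very small class.

\begin{lemma} \label{class} For each $\delta>0$ there is $c=c(\delta)>0$ such
that, with probability at least $1-e^{-cn^2}$, the conjugacy class of $A$ has
uniform measure at least $e^{-\delta n^2}$.
\end{lemma}

\begin{proof}
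It is enough to treat one component $F_q$. Let $A_j$ be the leading $j \times j$
block of $A$, and let $\alpha \in \bar{F}_q$. The dimension of
$\ker(A_j-\alpha)$ rises by at most one in passing to $j+1$. It rises only if the
first $j$ entries of row $j+1$ annihilate this kernel.

If $\dim\ker(A-\alpha) \geq 2t$, there are $t$ steps at which the dimension rises
from a value at least $t$. The steps can be chosen in at most $2^n$ ways. At the
first of them $\alpha$ is one of at most $n$ eigenvalues of the block already
revealed. By the Odlyzko Bound, the probability that such an $\alpha$ exists is
at most $n2^n(1-\eps)^{t^2}$.

If no such $\alpha$ exists, the $F_q[z]$-module defined by $A$ has fewer than
$2t$ generators. So at most $q^{2tn}$ matrices commute with $A$, and its class
has measure at least $q^{-2tn}/4$. Take $t$ to be a small multiple of $n$.
\end{proof}

\section{Entropy: The Image of a Random Vector} \label{Entropy}

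Say that a random $n \times n$ matrix $V$ is $\kappa$-spread if, for all
subgroups $L$ and homomorphisms $f$,
\[ \Prob(\pi_L V=f) \leq e^{\kappa n^2}[G:L]^{-c_1n} . \]
The aim of this section is Proposition \ref{vector}, which says that such a
matrix sends an admissible vector to one of nearly full entropy.

Fix small $\kappa,\mu>0$. Fix also a law $\nu$ on the vectors of weight at most
one in $G$ such that
\begin{equation} \label{nu}
|\E_{\xi \sim \nu}\chi(z \cdot \xi)| \leq 1-(1-\rho)|z|/n
\qquad \mbox{for all } z \in G.
\end{equation}
An $m$-system of cost $(b,\Lambda)$, where $b \geq 1$, is a tuple of random
variables $(V,Y,\xi_1,\ldots,\xi_m)$ such that:

\begin{enumerate}
\item $V$ is $2\kappa$-spread.
\item $\Ent(Y) \leq b\log|G|$.
\item The conditional law of $(\xi_1,\ldots,\xi_m)$ given $(V,Y)$ has average
relative entropy at most $\Lambda$ with respect to the product law $\nu^m$.
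\end{enumerate}

Write $y=\xi_1+\cdots+\xi_m$, and let $d(m,b,\Lambda)$ be the supremum of
$\df(Vy|Y)$ over all such systems. In the next two lemmas $m \leq \mu n$, and $m$
exceeds a large constant. The constants in them do not depend on
$\kappa,\mu,\nu$. Put
\[ \mathcal{E}(m,b,\Lambda) = b+n\big(\kappa+\beta(\mu)+\Lambda/m\big). \]

\begin{lemma} \label{quotient} There is a constant $\Gamma_1$ such that, for every
$m$-system of cost $(b,\Lambda)$ and every subgroup $L$ depending on $Y$,
\[ \E\log[G:L] \leq \Gamma_1\big(\Ent(\pi_LVy|Y)+\mathcal{E}(m,b,\Lambda)\big). \]
\end{lemma}

\begin{proof}
Given $(V,Y)$, take $J=\lceil 8\log_2|G| \rceil$ independent samples
$y^1,\ldots,y^J$ of $y$, and let $M$ be the subgroup they generate. The pairs
$(y^j,\pi_LVy^j)$ determine $\pi_LV$ on $M$. A homomorphism $M \to G/L$ has at
most $[G:L]^{\log_2[G:M]}$ extensions to $G$. Each $y^j$ is $\mu$-sparse, so
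\[ \Ent(\pi_LV|Y) \leq J\beta(\mu)n+J\,\Ent(\pi_LVy|Y)
+\E\big(\log[G:L]\,\log_2[G:M]\big). \]
On the other hand, since $V$ is $2\kappa$-spread,
\[ \Ent(\pi_LV|Y) \geq c_1n\,\E\log[G:L]-2\kappa n^2-b\log|G| . \]
The lemma follows on dividing by $n$, once we show that
$\log_2[G:M] \leq c_1n/2$ except with probability $O(\Lambda/m+e^{-cn})$.

Let $M'$ be any subgroup with $\log_2[G:M']>c_1n/2$. For a small constant
$\delta_0$, at most $2^{c_1n/4}$ vectors are $\delta_0$-sparse. Average the
$m$th power of (\ref{nu}) over the annihilator of $M'$. This shows that, under
$\nu^m$, the chance that $y \in M'$ is at most
\[ 2^{-c_1n/4}+e^{-(1-\rho)\delta_0m} \leq e^{-c_2m} \]
for a constant $c_2>0$. Except with probability $O(\Lambda/m)$, the relative
entropy given $(V,Y)$ is at most $c_2m/4$. In that case the Gibbs Inequality
gives $\Prob(y \in M'|V,Y) \leq 1/2$ for every such $M'$.

So as long as the index exceeds $2^{c_1n/2}$, each new sample at least halves it
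with probability at least $1/2$. The index can be halved at most $J/8$ times.
Chernoff's bound completes the proof.
\end{proof}

Lemma \ref{double} shows that doubling the number of summands reduces the
deficiency by a constant factor.

\begin{lemma} \label{double} There are constants $K \geq 1$ and $0<\tau<1$ such
that
\[ d(2m,b,\Lambda) \leq \tau\, d(m,b+K,K\Lambda)
+\Gamma_1\,\mathcal{E}(m,b+K,K\Lambda). \]
\end{lemma}

\begin{proof}
Take a $2m$-system of cost $(b,\Lambda)$ and split the $\xi$'s into two blocks of
length $m$. Given $V$, $Y$ and the first block, take $K$ independent copies of
the second block. By the chain rule, the $K+1$ blocks together have average
relative entropy at most $K\Lambda$ given $(V,Y)$. The same bound therefore holds
for any one block, given $(V,Y)$ and any function of $V$ and the other blocks.

Let $u$ be $V$ times the sum of the first block, and let $v_1,\ldots,v_K$ be the
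corresponding vectors for the copies. Put $Y_i=(Y,v_1,\ldots,v_i)$ and
$d=d(m,b+K,K\Lambda)$. By the previous paragraph, all of the deficiencies
$\df(u|Y_i)$ and $\df(v_{i+1}|Y_i)$ are at most $d$. Since
\[ \Inf(u;v_{i+1}|Y_i) = \df(u|Y_{i+1})-\df(u|Y_i), \]
there is an $i<K$ for which this mutual information is at most $d/K$. Write
$v=v_{i+1}$ and $d^*=\df(u+v|Y)$. Then $d^*$ is the deficiency of the original
system, and
\[ d^* \leq \df(u+v|Y_i) \leq \df(u+v|Y_{i+1}) = \df(u|Y_{i+1}). \]

Apply the Balog-Szemer\'edi-Gowers Inequality to $u,v$, conditionally on $Y_i$.
The conditional laws of $u$ given $Y_{i+1}$ have average self-distance at most
\[ \frac{3d}{K}+\df(u|Y_i)+\df(v|Y_i)-2\df(u+v|Y_i)
\leq \frac{3d}{K}+2(d-d^*). \]
Call the right side $d'$. The Freiman-Ruzsa Theorem gives a subgroup $L$,
depending only on $Y_{i+1}$, with
\[ \Ent(\pi_Lu|Y_{i+1}) \leq \Gamma_0d', \qquad
\df(u|Y_{i+1}) \leq \E\log[G:L]+\Gamma_0d' . \]
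Now $V$, $Y_{i+1}$ and the first block form an $m$-system of cost
$(b+K,K\Lambda)$. With $\Gamma=\Gamma_0(\Gamma_1+1)$, Lemma \ref{quotient} gives
\[ d^* \leq \Gamma\Big(\frac{3d}{K}+2d-2d^*\Big)
+\Gamma_1\,\mathcal{E}(m,b+K,K\Lambda). \]
Take $K=\lceil 6\Gamma \rceil$ and $\tau=(2\Gamma+\frac12)/(2\Gamma+1)$, and solve
for $d^*$.
\end{proof}

\begin{prop} \label{vector} For each $\delta>0$ there is $\kappa>0$ such that the
following holds for large $n$. If $V$ is $\kappa$-spread, $x$ is an admissible
vector independent of $V$, and $S \subset G$ has $U(S) \leq e^{-\delta n}$, then
$\Prob(Vx \in S) \leq e^{-\kappa n}$.
\end{prop}

\begin{proof}
Suppose not. Let $m=2^T\lfloor \mu n/2^T \rfloor$, where the constants $T$ and
$\mu \leq 1/2$ are chosen below. Let $x^0$ be a copy of $x$. Independently for
$1 \leq i \leq m$, choose a uniform position $j_i$ and a value $a_i$ distributed
as $x_{j_i}$, and put $\xi_i=(a_i-x^0_{j_i})e_{j_i}$. The positions are distinct
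with probability at least $e^{-m^2/n}$, and in that case $x^0+y$ has the law of
$x$. So we may fix $x^0$ so that
\[ \Prob\big(V(x^0+y) \in S\big) \geq e^{-\Lambda}, \qquad
\Lambda=\kappa n+m^2/n . \]
With $x^0$ fixed, the $\xi_i$ are independent with a common law $\nu$ satisfying
(\ref{nu}).

Condition on the displayed event and let $Y=Vx^0$. The result is an $m$-system of
cost $(1,\Lambda)$ with $\df(Vy|Y) \geq \delta n$. Apply Lemma \ref{double} $T$
times and divide by $n$ to get
\[ \delta \leq \tau^T\log|R|
+\Gamma_1T\Big(\kappa+\beta(\mu)+(2K)^T\big(\kappa/\mu+\mu\big)\Big)+o(1). \]
This is false if $T$ is chosen large, then $\mu$ small, and then $\kappa$ small.
\end{proof}

Combining this with Section \ref{Conjugating} gives a first, crude bound for
triples.

\begin{prop} \label{crude} For each $\delta>0$ and every sufficiently small
$\kappa>0$ there is $c=c(\delta,\kappa)>0$ such that, for large $n$ and
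$k \leq \kappa n$,
\[ \Phi(n,k,\delta\kappa n^2) \leq e^{-cn^2}. \]
\end{prop}

\begin{proof}
Let $\kappa'$ be the constant of Proposition \ref{vector} for $\delta/8$, and
suppose $\kappa \leq \kappa'/(8\log|R|)$. Let $S$ be invariant with
$U(S) \leq e^{-\delta\kappa n^2}$. Choose a representative $A_0$ of each of the
$e^{O(n)}$ conjugacy classes. For each $A$ choose $V$ so that $VAV^{-1}=A_0$ is a
representative.

Then $(A,B,C) \in S$ exactly when $(BV^{-1},VC)$ lies in the fiber
$S_0 \subset G^{2k}$ of $S$ over $A_0$. By Lemma \ref{class} we may ignore classes
of measure below $e^{-\delta\kappa n^2/2}$. For the other classes, invariance
gives $U(S_0) \leq e^{-\delta\kappa n^2/2}$.

Given $A$, reveal the rows of $BV^{-1}$ and the columns of $VC$ one at a time. For
a prefix $p$ of this sequence, consider the density of $S_0$ among the
completions of $p$. Let $S_p$ be the set of next vectors which multiply this
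density by more than $e^{\delta n/8}$. Then $U(S_p) \leq e^{-\delta n/8}$ by
Markov's inequality. No step multiplies the density by more than $|G|$. So if the
whole sequence lies in $S_0$, at least $\delta\kappa n/(4\log|R|)$ of its vectors
fall in the corresponding set $S_p$.

Fix $A_0$ and $p$. Consider the event that $A$ is conjugate to $A_0$ and that,
given $A$, the next vector has chance more than $e^{-\kappa' n}$ of lying in
$S_p$. This event has probability at most $e^{-\kappa' n^2/2}$. Otherwise, by
Lemma \ref{spread}, conditioning on it would make $V$ a $\kappa'$-spread matrix,
contrary to Proposition \ref{vector}. For rows the same argument applies to
$(V^{-1})^T$, which conjugates $A^T$ to $A_0^T$.

There are at most $e^{O(n)+\kappa' n^2/4}$ pairs $(A_0,p)$. So with probability
$1-e^{-cn^2}$ none of these events occurs. For such $A$, the chance that the
sequence lies in $S_0$ is at most
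$2^{2k}\exp(-\kappa'\delta\kappa n^2/(4\log|R|))$.
\end{proof}

\section{Fourier Analysis: Low Frequencies} \label{Low}

Every function on $n \times n$ matrices is a combination of the characters
$A \mapsto \chi(\tr \Xi A)$. Let $\ell=\lfloor \eta n \rfloor$, for a small
constant $\eta$. Call the frequency $\Xi$ low if $\Xi=\alpha I+E$, where
$\alpha \in R$ and every component of $E$ has rank at most $\ell$. Such a
representation is unique. This section shows that low frequencies cannot tell an
admissible matrix from a uniform one, after a random conjugation which fixes $B$
and $C$. Throughout, $k \leq \ell$.

Put $\gamma(\delta)=2\beta(\delta)/\eps$ and
$\gamma'(\delta)=\beta(\delta)+(\gamma(\delta)+5\eta)\log|R|$. Choose $\delta_1$,
then $\delta_2$, so that $\gamma(\delta_1),\gamma(\delta_2)<1$ and, for all small
$\eta$,
\begin{equation} \label{deltas}
\gamma'(\delta_1) \leq \frac{\log 2}{6}, \qquad
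\gamma'(\delta_2) \leq \frac{\delta_1\log(1/\rho)}{10}.
\end{equation}
The constant $\eta$ is chosen last, small enough for each estimate below.

Call an $n \times k$ matrix $C$ over $F_q$ generic if the following holds for
$\delta=\delta_1,\delta_2$. Whenever $Z$ is spanned by $a$ vectors which are
$\delta$-sparse, with $0 \leq a \leq 2\ell$,
\[ \dim\{v \in F_q^k : Cv \in Z\} \leq \gamma(\delta)a . \]
Taking $a=0$ and $a=1$ shows that $C$ has full rank and that no non-zero vector in
its column space is $\delta_1$-sparse. Let $\cG$ be the event that all components
of $C$ and of $B^T$ are generic.

\begin{lemma} \label{generic} For admissible $(B,C)$ one has
$\Prob(\cG) \geq 1-e^{-cn}$. Every non-negative invariant function $F(B,C)$
satisfies $\E(1_{\cG}F) \leq (1+e^{-cn})\,\E_UF$.
\end{lemma}

\begin{proof}
If a component $C$ is not generic, then $CM=ZN$, where $M$ is $k \times a'$ of
rank $a'>\gamma(\delta)a$, the matrix $Z$ has $a$ sparse columns, and $N$ is
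$a \times a'$. For given $a,a'$ there are at most $(q^{3\ell}e^{\eps n/2})^{a'}$
choices of $M,Z,N$. By the Odlyzko Bound each succeeds with probability at most
$e^{-\eps a'n}$. Summing proves the first claim.

Pairs $(B,C)$ of full rank with a given product $BC$ form a single orbit. Indeed,
given two such pairs, one can match the columns of the two $C$'s, extend this to
match the kernels of the two $B$'s, and then extend to the whole space. Under $U$
each of these orbits has measure at least $|R|^{-k^2}(1-e^{-cn})$. If $C$ is
generic, Fourier inversion shows that each row of $BC$ takes a given value with
probability at most $|R|^{-k}(1+|R|^k\rho^{\delta_1n})$. So $\cG$ meets each orbit
in probability at most $|R|^{-k^2}(1+e^{-cn})$. This proves the second claim.
\end{proof}

Now fix $(B,C) \in \cG$, and let $g$ be uniform in its stabilizer. The components
of $g$ are independent. For a matrix $E$ over one component $F_q$, let $\off(E)$
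be its number of non-zero off-diagonal entries, and put
\[ \omega(E)=\E\,\rho^{\off(gEg^{-1})} . \]

\begin{lemma} \label{weight} There is $c_3>0$, not depending on $\eta$, such that
$\omega(E) \leq q^{-jn}e^{-c_3jn}$ whenever $E$ has rank $j$ with
$1 \leq j \leq 2\ell$.
\end{lemma}

\begin{proof}
Let $E'=gEg^{-1}$ and $\delta \in \{\delta_1,\delta_2\}$. Let $p_{\delta}(a,b)$ be
the probability that the column space of $E'$ contains $a$ independent
$\delta$-sparse vectors and its row space contains $b$. We claim that
\begin{equation} \label{pab}
p_{\delta}(a,b) \leq 4\big(q^{-n}e^{\gamma'(\delta)n}\big)^{a+b}.
\end{equation}

The stabilizer consists of the invertible matrices $I+N$, where $N$ is a linear
map from $F_q^n/{\rm im}\,C$ to $\ker B$. For uniform $N$, the determinant of
$I+N$ is distributed as that of a uniform square matrix, whose size is the rank of
the natural map $\ker B \to F_q^n/{\rm im}\,C$. So at the cost of a factor $4$ we
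may take $N$ uniform.

The sparse vectors can be chosen in at most $e^{\beta(\delta)n(a+b)}$ ways. By
genericity, we may keep $a^* \geq (1-\gamma(\delta))a$ columns $z$ independent
modulo ${\rm im}\,C$, and $b^* \geq (1-\gamma(\delta))b$ rows $z'$ independent
modulo the row space of $B$. Choose the vectors $u=g^{-1}z$ and $v=z'g$ in the
column and row spaces of $E$, in at most $q^{j(a+b)}$ ways. The $u$'s must be
independent modulo ${\rm im}\,C$. The equations $Nu=z-u$ and $z'N=v-z'$ then hold
with probability at most $q^{-a^*(n-k)-b^*(n-k-a^*)}$. Multiplying these bounds
and using $k+2j \leq 5\ell$ proves (\ref{pab}).

Let $x=\off(E')$. We bound $\E\rho^x$ by considering three ranges.

\begin{enumerate}

\item If $x \geq \delta_2^2n^2/2$, then $\rho^x \leq q^{-2jn}$, as $\eta$ is
small.

\item Suppose $\delta_1jn/5 \leq x<\delta_2^2n^2/2$. Then at most $\delta_2n$
columns of $E'$ fail to be $\delta_2$-sparse. Let the sparse columns span a space
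of dimension $a$. Applying to $E'$ the functionals which vanish on this space gives
a subspace of the row space of dimension $j-a$. Its vectors are supported on the
remaining columns, so they are $\delta_2$-sparse. By (\ref{pab}) and
(\ref{deltas}) this range contributes at most
\[ \rho^{\delta_1jn/5}\sum_{a=0}^j p_{\delta_2}(a,j-a)
\leq 4(j+1)q^{-jn}\rho^{\delta_1jn/10}. \]

\item Suppose $x<\delta_1jn/5$. Any $j$ independent columns have total weight at
most $x+j \leq \delta_1jn/4$, so at least $3j/4$ of them are $\delta_1$-sparse.
The same is true of rows. By (\ref{pab}) and (\ref{deltas}) this has probability
at most $4q^{-5jn/4}$.

\end{enumerate}

Adding the three contributions proves the lemma.
\end{proof}

\begin{prop} \label{low} Let $A$ be admissible and independent of $g$. If
$f_1,f_2$ have only low frequencies, then
\[ \big|\E\,(f_1\bar{f}_2)(gAg^{-1})-\E_U\,f_1\bar{f}_2\big|
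\leq e^{-cn}\|f_1\|\,\|f_2\| . \]
\end{prop}

\begin{proof}
Consider the Gram matrix of the low characters under the law of $gAg^{-1}$. We must
show that it differs from the identity by at most $e^{-cn}$ in operator norm. By
(\ref{rho}), its entry at $(\alpha I+E,\alpha'I+E')$ has modulus at most
$\prod_i\omega(E_i'-E_i)$. If $E=E'$ and $\alpha \neq \alpha'$, it has modulus at
most $\rho^n$. Apply Schur's test with weights $\prod_i q_i^{-n\rk E_i}$. It then
suffices to show, over a single field and for $\rk E \leq \ell$, that
\begin{equation} \label{schur}
\sum_{N:\ 1 \leq \rk N \leq 2\ell}\omega(N)\,q^{-n(\rk(E+N)-\rk E)} \leq e^{-cn}.
\end{equation}

Suppose $N$ has rank $j$, and its column and row spaces meet those of $E$ in
dimensions $a$ and $b$. Sylvester's rank inequality gives
$\rk(E+N) \geq \rk E+j-a-b$. There are at most $q^{(2j-a-b)n+(a+b)\ell+j^2}$ such
$N$. By Lemma \ref{weight}, the left side of (\ref{schur}) is at most
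$\sum_{j \geq 1}(j+1)^2q^{4j\ell}e^{-c_3jn}$. This is exponentially small when
$\eta$ is small.
\end{proof}

\section{Fourier Analysis: Averaging over Columns} \label{Averaging}

The remaining frequencies are damped by making a few columns of $A$ uniform. The
reason is the following count.

\begin{lemma} \label{high} Let $\Xi$ be an $n \times n$ matrix over $F_q$ with
$\rk(\Xi-\alpha I)>\ell$ for all $\alpha \in F_q$, and let
$1 \leq s \leq \ell/10$. A uniform $s$-dimensional space of row vectors is
preserved by $\Xi$ with probability at most $2^{-s\ell/4}$.
\end{lemma}

\begin{proof}
Choose $v_1,\ldots,v_s$ uniformly. They are linearly independent with probability
at least $1/4$. At step $i$, adjoin $v_i$ and $v_i\Xi$ to the span $Z$ of the
earlier such vectors. The dimension rises by two unless $v_i \in Z$ or
$v_i(\Xi-\alpha I) \in Z$ for some $\alpha$. This exception has probability at most
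$2q^{2s+1-\ell}$. If the span of the $v_i$ is preserved, at least $s/2$ steps are
exceptional. The probability in question is thus at most
$4 \cdot 2^s(2q^{2s+1-\ell})^{s/2} \leq 2^{-s\ell/4}$.
\end{proof}

Given $s$, split off the last $s$ coordinates and write a triple as
\[ \left(\begin{array}{c|c} A & C \\ \hline B & \end{array}\right) =
\left(\begin{array}{cc|c} A' & X & C' \\ B_1 & * & * \\ \hline
B_2 & * & \end{array}\right). \]
Let $B'$ consist of the rows of $B_1$ and $B_2$. We call $(A',B',C')$ the inner
triple, and the $s^2+2ks$ starred entries the corner. The subgroup $GL(n-s,R)$ acts
on the inner triple in the usual way, sends $X$ to $gX$, and fixes the corner. For a
function $\psi$ on triples, let $\psi^*$ be its average over uniform $X$.

\begin{prop} \label{average} There are $\kappa_0,c_4>0$ such that the following
holds for $k \leq \kappa_0n$ and $1 \leq s \leq \kappa_0n$. Let $\psi \geq 0$ be
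invariant with $\|\psi\| \leq 1$. Then $\psi^*=\psi_0+\psi_1$, where, under any
admissible law,
\begin{enumerate}
\item $\E(1_{\cG}\psi_0) \leq 1+O(e^{-cn})$ and $\E(1_{\cG}\psi_0^2) \leq 3$,
\item $\Prob(|\psi_1|>e^{-c_4sn}) \leq \Phi(n-s,k+s,c_4sn)$.
\end{enumerate}
\end{prop}

\begin{proof}
Expand $\psi$ in characters of $A$, with coefficients $\hat{\psi}(\Xi;B,C)$. Write
$\psi=\psi_{\rm low}+\psi_{\rm high}$ according to whether $\Xi$ is low. Both parts
are real and invariant. Put $\psi_0=\psi_{\rm low}^*$ and
$\psi_1=\psi_{\rm high}^*$.

Making $X$ uniform turns an admissible law into another admissible law $Q$, and does
not affect $\cG$. By Jensen's inequality it suffices to prove part 1 for
$\psi_{\rm low}$ under $Q$. Let $F_1(B,C)$ and $F_2(B,C)$ be the averages of $\psi$
and $\psi^2$ over uniform $A$. These are non-negative and invariant, with
$\E_UF_1 \leq 1$ and $\E_UF_2 \leq 1$. For $(B,C) \in \cG$, the function
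$\psi_{\rm low}(\cdot,B,C)$ is invariant under the stabilizer of $(B,C)$. So
Proposition \ref{low} gives
\[ \E_Q(\psi_{\rm low}|B,C) \leq F_1+e^{-cn}F_2^{1/2}, \qquad
\E_Q(\psi_{\rm low}^2|B,C) \leq 2F_2 . \]
Part 1 now follows from Lemma \ref{generic}.

Averaging over $X$ kills the frequency $\Xi$ unless $\Xi$ preserves the span of the
last $s$ coordinate row vectors. By invariance, $\E_U|\hat{\psi}(\Xi;B,C)|^2$ is
constant on each conjugacy class of $\Xi$. If $\Xi$ is not low, one of its
components satisfies the hypothesis of Lemma \ref{high}. Parseval's identity
therefore gives $\|\psi_1\|^2 \leq 2^{-s\ell/4}$.

Choose $\kappa_0$ and $c_4$ so that $\kappa_0n \leq \ell/10$, and so that
$|R|^{3\kappa_0n}$ and $e^{3c_4n}$ are at most $2^{\ell/8}$. Let $S$ be the set of
inner triples for which some corner makes $|\psi_1|>e^{-c_4sn}$. It is invariant
under $GL(n-s,R)$, and Chebyshev's inequality gives
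\[ U(S) \leq |R|^{s^2+2ks}\,e^{2c_4sn}\,2^{-s\ell/4} \leq e^{-c_4sn}. \]
This proves part 2.
\end{proof}

\section{The Universality Theorem} \label{Universality}

Proposition \ref{average} is used twice. The first use carries the bound of
Proposition \ref{crude} from sets of measure $e^{-cn^2}$ to sets of measure
$e^{-cn}$.

\begin{lemma} \label{tail} There is $\kappa_1>0$ such that
$\Phi(n,k,c_4n) \leq e^{-cn}$ for $k \leq \kappa_1n$.
\end{lemma}

\begin{proof}
Write $\Phi_s(n,k)=\Phi(n,k,c_4sn)$. We claim that for $k,2s \leq \kappa_0n$ and any
$K \geq 1$,
\begin{equation} \label{tailrec}
\begin{split}
\Phi_s(n,k) \leq {} & O(e^{-cn})+\Phi_{2s}(n-2s,k+2s) \\
& +\Phi(n-2s,k+2Ks,Kc_4sn/5)^{1/K}.
\end{split}
\end{equation}

Put $t=c_4sn$, and let $S$ be invariant with $U(S) \leq e^{-t}$. Apply Proposition
\ref{average} to $\psi=e^{t/2}1_S$, with $2s$ in place of $s$. By Lemma
\ref{generic} and Chebyshev's inequality, $|\psi_0| \leq e^{t/4}$ and
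$|\psi_1| \leq 1$ outside an event whose probability is covered by the first two
terms of (\ref{tailrec}). Outside that event, the fraction of blocks $X$ which
complete the other entries to a point of $S$ is at most
$2e^{-t/4} \leq e^{-t/5}$.

Let $S'$ be the part of $S$ where this fraction is at most $e^{-t/5}$. Fix the
corner, and append $K$ independent copies of $X$ to $C'$. The event that every copy
gives a point of $S'$ is invariant under $GL(n-2s,R)$, and has uniform measure at
most $e^{-Kt/5}$. By Jensen's inequality its probability is at least the $K$th power
of the probability of $S'$ given the corner. This proves (\ref{tailrec}).

Let $\delta=c_4/100$, and take $\kappa \leq \min(1,\kappa_0/2)$ small enough for
Proposition \ref{crude}. Start from $\Phi_1(N,k)$ with $k \leq \kappa N/2$. Apply
(\ref{tailrec}) for $s=1,2,4,\ldots$ as long as $s \leq \kappa N/100$, each time with
$K=\lceil \kappa N/(20s) \rceil$. In total the matrix size falls, and $k$ rises, by
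at most $\kappa N/25$. So at each step
\[ k+2Ks \leq \kappa(n-2s), \qquad Kc_4sn/5 \geq \delta\kappa(n-2s)^2 . \]
By Proposition \ref{crude}, the last term of (\ref{tailrec}) is at most
$e^{-cN^2/K} \leq e^{-cN}$. When the process stops, $c_4sn \geq \delta\kappa n^2$,
so Proposition \ref{crude} also bounds the remaining $\Phi_s$. There are
$O(\log N)$ steps, and the lemma holds with $\kappa_1=\kappa/2$.
\end{proof}

The second use of Proposition \ref{average} gives the main result.

\begin{theorem} \label{main} There are $\kappa,c>0$, depending only on $R$ and
$\eps$, such that $\Delta(n,k)=O(e^{-cn})$ for $k \leq \kappa n$. In particular, let
$A$ be an $n \times n$ matrix over $R$ with independent $\eps$-balanced entries. Then
for every union $S$ of conjugacy classes,
\[ |\Prob(A \in S)-U(S)| = O(e^{-cn}). \]
\end{theorem}

\begin{proof}
We show that, for $k+1 \leq \kappa_1(n-1)$,
\begin{equation} \label{mainrec}
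\Delta(n,k) \leq \tfrac12\Delta(n-1,k+4)+O(e^{-cn}).
\end{equation}

Let $P$ be admissible, and let $\psi$ be the square root of the density of $\bar{P}$
with respect to $U$. Then $\psi$ is invariant, $\|\psi\|=1$, and
$D(\bar{P}\|U)=2\E_P\log\psi$. Use the block decomposition with $s=1$, and let $P'$
be the average of $P$ over $GL(n-1,R)$. The functions $\psi$ and $\psi^*$ have the
same laws under $P$ and $P'$. Under $P'$ the corner is independent of the other
entries. Applying the Gibbs Inequality to the conditional law of $X$ gives
\begin{equation} \label{gibbs}
\E_P\log\psi \leq \df_{P'}(X|A',B',C')+\E_P\log\psi^* .
\end{equation}

To bound the first term, append four independent copies of $X$ to $C'$ and then
average over $GL(n-1,R)$. The result has deficiency at most $\Delta(n-1,k+4)$. Each
copy, together with the inner triple, has the same law as under $P'$. By the chain
rule,
\[ 4\,\df_{P'}(X|A',B',C') \leq \Delta(n-1,k+4). \]

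For the second term, let $\cG'$ be the event that $\cG$ holds and
$|\psi_1| \leq e^{-c_4n}$. Lemma \ref{generic}, Proposition \ref{average} and Lemma
\ref{tail} show that $\cG'$ fails with probability $O(e^{-cn})$. Off $\cG'$ we use the
trivial bound $\log\psi^* \leq O(n^2)$. On $\cG'$ we use
$\log\psi^* \leq \psi_0-1+e^{-c_4n}$. By Cauchy-Schwarz and Proposition
\ref{average},
\[ \E(1_{\cG'}\psi_0) \leq \E(1_{\cG}\psi_0)
+\big(3\,\Prob(\cG \setminus \cG')\big)^{1/2} \leq 1+O(e^{-cn}). \]
Hence $\E_P\log\psi^* \leq O(e^{-cn})$, and (\ref{gibbs}) gives (\ref{mainrec}).

Starting from $k \leq \kappa_1n/2$, apply (\ref{mainrec})
$\lfloor \kappa_1n/20 \rfloor$ times and finish with the trivial bound
$\Delta=O(n^2)$. This proves the first assertion. The second follows from the case
$k=0$ and Pinsker's inequality, since $P(S)=\bar{P}(S)$.
\end{proof}

The trace shows that the theorem is sharp in two ways. Suppose the entries are
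independent copies of one random variable $x$.

\begin{enumerate}

\item If $x$ is supported on a coset of a proper additive subgroup, then so is
$\tr A$, and the conclusion fails. Every other law is $\eps$-balanced for some
$\eps$. So the theorem covers exactly the laws for which its conclusion is true.

\item If $x$ is not uniform, then $\E\chi(tx) \neq 0$ for some $t \neq 0$. Since
$\E\chi(t\tr A)=(\E\chi(tx))^n$, the total variation distance is at least
$\frac12|\E\chi(tx)|^n$. So the error cannot be smaller than exponential.

\end{enumerate}

\section{Relation with the Hall-Littlewood Measures} \label{HL}

Take $R=F_q$ and $0<u<1$. For a monic irreducible $\phi \neq z$ of degree $m_{\phi}$,
put $Q=q^{m_{\phi}}$. Let $M_{\phi,u}$ be the Hall-Littlewood measure of
\cite[Theorem 3]{Ful}, namely
\[ M_{\phi,u}(\lambda)=\prod_{j \geq 1}\Big(1-\frac{u^{m_{\phi}}}{Q^j}\Big)\,
\frac{u^{m_{\phi}|\lambda|}}
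{\prod_i Q^{(\lambda_i')^2}\prod_{j=1}^{m_i(\lambda)}(1-Q^{-j})}. \]
Here $\lambda'$ is the dual partition and $m_i(\lambda)$ counts the parts equal to
$i$. Let $(\Lambda_{\phi})$ be independent partitions with these laws.

\begin{cor} \label{corHL} For each $n$ let $A_n$ be an admissible $n \times n$ matrix
over $F_q$, conditioned to be invertible.
\begin{enumerate}
\item The whole family $(\lambda_{\phi}(A_n))$ is within total variation distance
$O(e^{-cn})$ of $(\Lambda_{\phi})$ conditioned on
$\sum_{\phi}m_{\phi}|\Lambda_{\phi}|=n$.
\item If $n$ is chosen with probability $(1-u)u^n$, then $(\lambda_{\phi}(A_n))$ is
within total variation distance $O(1-u)$ of $(\Lambda_{\phi})$.
\end{enumerate}
\end{cor}

\begin{proof}
The conditioning makes sense, since all leading minors are non-zero with probability
at least $\eps^n$. For uniform matrices both distances are zero, by Fulman's theorem.
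Invertibility depends only on the conjugacy class and has uniform probability above
$1/4$. So Theorem \ref{main} gives part 1, and averaging over $n$ gives part 2.
\end{proof}

Theorem \ref{main} also applies to events which involve only polynomials of large
degree. Here is one example.

\begin{cor} The characteristic polynomial of an admissible $n \times n$ matrix over
$F_q$ is irreducible with probability
$\frac1n\prod_{i \geq 1}(1-q^{-i})+O(e^{-cn})$.
\end{cor}

\begin{proof}
There are $q^n/n+O(q^{n/2})$ monic irreducible polynomials of degree $n$. Each belongs
to exactly $|GL(n,q)|/(q^n-1)$ matrices. Now apply Theorem \ref{main}.
\end{proof}

\section{Integer Matrices: Irreducibility and the Galois Group} \label{Integer}

Eberhard \cite{Eb}, following Bary-Soroker and Kozma \cite{BSK}, studied an integer
matrix through its reductions modulo a few primes. We need three of his results. The
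first two concern only uniform matrices.

\begin{enumerate}

\item Take independent uniform $n \times n$ matrices modulo four fixed distinct
primes. With probability $1-o(1)$ there is no $d \in [n^{1/4},n/2]$ such that all
four characteristic polynomials have a divisor of degree $d$. This is contained in
the first proposition of \cite[Section 2]{Eb}.

\item For a fixed prime $p$ there is a set $\mathcal{B}_n$ of monic polynomials of
degree $n$ over $F_p$ with two properties. The characteristic polynomial of a uniform
matrix lies in $\mathcal{B}_n$ with probability $o(1)$. Every irreducible monic
integer polynomial of degree $n$ whose reduction is not in $\mathcal{B}_n$ has Galois
group $A_n$ or $S_n$. This is shown in the proof of the second proposition of
\cite[Section 2]{Eb}.

\item A matrix over $F_p$ with independent $\eps$-balanced entries is singular with
probability $O(1/p+e^{-cn})$, with constants depending only on $\eps$
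\cite[Theorem 1.4]{Eb}.

\end{enumerate}

Theorem \ref{main} lets us apply the first two to arbitrary entries. It also makes any
fixed number of primes available, which is what separates $S_n$ from $A_n$.

\begin{theorem} \label{Galois} Fix $h$ and $\eps>0$. Let $A$ be an $n \times n$ matrix
with independent integer entries in $[-h,h]$, none of which takes any one value with
probability above $1-\eps$. With probability tending to one, the characteristic
polynomial of $A$ is irreducible over $\mathbb{Q}$ and has Galois group $S_n$.
\end{theorem}

\begin{proof}
Fix distinct primes $p_1,\ldots,p_r>2h$, with $r \geq 4$. The entries are
$\eps$-balanced in $R=\mathbb{Z}/p_1 \cdots p_r\mathbb{Z}$. Let $f$ be the
characteristic polynomial. By Theorem \ref{main}, the reductions of $f$ modulo the
$p_i$ are jointly within $o(1)$ of the characteristic polynomials of independent
uniform matrices.

By the first result above, with probability $1-o(1)$ there is no factor of $f$ with
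degree in $[n^{1/4},n/2]$. The roots of $f$ have modulus at most $hn$, so there are
only $e^{O(\sqrt{n}\log n)}$ candidates for a monic factor of degree below $n^{1/4}$.
Each candidate has a root $a$ modulo some prime $p>\max(2h,e^n)$. If it divides $f$,
then $A-aI$ is singular modulo $p$. By the third result this has probability
$O(e^{-cn})$. So $f$ is irreducible with probability $1-o(1)$, and by the second
result its Galois group is then $A_n$ or $S_n$ with probability $1-o(1)$.

For $n \geq 2$ there are $p^n-p^{n-1}$ squarefree monic polynomials of degree $n$ over
$F_p$. The M\"obius function sums to zero over them, so exactly half have the
factorization type of an odd permutation. Each is the characteristic polynomial of at
least $|GL(n,p)|/p^n$ matrices. A uniform matrix therefore has such a characteristic
polynomial with probability at least $1/16$.

If one reduction of $f$ is of this kind, Dedekind's theorem puts an odd permutation in
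the Galois group. So the group is $A_n$ with probability at most $(15/16)^r+o(1)$.
Since $r$ is arbitrary, the theorem follows.
\end{proof}

\section{Suggestions for Future Research} \label{Suggestions}

We close with three questions which the present methods leave open.

\begin{enumerate}

\item Let $\eps$ tend to zero with $n$. For finitely many polynomials $\phi$ over a
prime field, Shen \cite{Sh3} showed that $n\eps-\log n \to \infty$ is enough. Theorem
\ref{main} assumes that $\eps$ is fixed. Does the whole canonical form remain
universal in Shen's range?

\item Find analogs for symmetric, alternating and Hermitian matrices. The statement
will need care, since $\tr A^2$ is constant for a symmetric matrix with entries
$\pm 1$.

\item Determine the best constant $c$ in Theorem \ref{main}, and allow $R$ to grow
with $n$. This should give a good rate in Theorem \ref{Galois}. We have proved no rate
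there, whereas Eberhard obtains an exponential bound on the probability of
reducibility under the extended Riemann hypothesis.

\end{enumerate}

\end{document}
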